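\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hil}{\mathcal H}
\newcommand{\Bes}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\bS}{\mathbf S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bI}{\mathbf I}
\newcommand{\bU}{\mathbf U}
\newcommand{\f}{\mathbf f}
\newcommand{\w}{\mathbf w}
\newcommand{\p}{\mathbf p}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
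\newtheorem{cor}{Corollary}[section]

\title{The regularity threshold for blowup stability of wave maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The explicit self-similar wave map from $\R^{1,d}$ to $\Sp^d$, $d\ge3$, is known to be stable under nonsymmetric perturbations that are small in $H^k$, $k\gtrsim d^{3/2}$. We determine the exact threshold. Stability holds in the critical Besov space $B^{d/2}_{2,1}$ and, with a power rate, in $H^s$ for every $s>\frac d2$. It fails in $H^{d/2}$ and in every $B^{d/2}_{2,q}$ with $q>1$: arbitrarily small smooth perturbations can produce any prescribed Lorentz boost and rotation of the blowup profile.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent For a scale-invariant equation, one expects a stable singularity to persist under all perturbations that are small in a scale-invariant norm. We examine this expectation for wave maps $U:\R^{1,d}\to\Sp^d\subseteq\R^{d+1}$, $d\ge3$, that is, for solutions of
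\begin{equation}\label{wm}
\pd^\mu\pd_\mu U+(\pd^\mu U\cdot\pd_\mu U)U=0 .
\end{equation}
The self-similar solution
\[
U_*(t,x)=V_*\Big(\frac x{1-t}\Big),\qquad V_*(\xi)=\frac1{d-2+|\xi|^2}\begin{pmatrix}2\sqrt{d-2}\,\xi\\ d-2-|\xi|^2\end{pmatrix},
\]
found in \cite{Sha,TS,BB}, blows up at $(1,0)$. Donninger and Moscatelli \cite{DM} proved that it is asymptotically stable, without symmetry assumptions, in $H^k\times H^{k-1}$ for $k\ge k_0(d)\simeq d^{3/2}$. The exponent suggested by scaling is $\frac d2$. We show that this exponent is attained, but only in the Besov space with summation index $1$.

Write $U[t]=(U(t,\cdot),\pd_tU(t,\cdot))$, $\B_R=\{x\in\R^d:|x|<R\}$, and
\[
\Hil^s=H^s\times H^{s-1},\qquad \Bes_q=B^{d/2}_{2,q}\times B^{d/2-1}_{2,q},\qquad \Bes=\Bes_1 .
\]
The domain is $\B=\B_1$ unless another one is displayed. Note that $\Hil^s\subseteq\Bes\subseteq\Bes_2=\Hil^{d/2}$ for $s>\frac d2$. Data $\mathbf F=(F_1,F_2)$ are \emph{admissible} if $|F_1|=1$ and $F_1\cdot F_2=0$.

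The rational map $U_\id(t,x):=U_*(t+1,x)$ is smooth on $\R^{1,d}\setminus\{0\}$. For $g=(O,L)$ in $G:=SO(d+1)\times SO_0(1,d)$ we put $U_g:=O\,U_\id\circ L^{-1}$ and $U_g^{T,X}(t,x):=U_g(t-T,x-X)$. If $U$ is defined on the cone $\mathcal C_{T,X}=\{0\le t<T,\ |x-X|\le T-t\}$, we measure its distance from $U_g^{T,X}$ by
\[
\mathbf D^{T,X}_g(t)(\xi):=\big(U-U_g^{T,X},\,(T-t)\pd_t(U-U_g^{T,X})\big)\big(t,X+(T-t)\xi\big),\qquad\xi\in\B .
\]

\begin{thm}\label{main}
For every $d\ge3$ there are $\delta_*,\alpha_*,C>0$ with the following property. Let $\mathbf F\in\Bes(\B_2)$ be admissible and $\eps:=\|\mathbf F-U_*[0]\|_{\Bes(\B_2)}\le\delta_*$. Then there exist $(T,X,g)$ and a wave map $U$ on $\mathcal C_{T,X}$ with data $\mathbf F$ such that
\begin{equation}\label{stab}
|T-1|+|X|+\dist(g,\id)+\sup_{0\le t<T}\|\mathbf D^{T,X}_g(t)\|_\Bes\le C\eps
\end{equation}
and $\|\mathbf D_g^{T,X}(t)\|_\Bes\to0$ as $t\nearrow T$.

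If moreover $\mathbf F\in\Hil^s(\B_2)$ with $s>\frac d2$, and $0<\alpha<\min\{s-\frac d2,\alpha_*\}$, then
\begin{equation}\label{rate}
\|\mathbf D_g^{T,X}(t)\|_{\Hil^s}\le M(T-t)^\alpha
\end{equation}
for some $M<\infty$. If $\eps$ is small enough depending on $(d,s,\alpha)$, one can take $M=C_{s,\alpha}\|\mathbf F-U_*[0]\|_{\Hil^s(\B_2)}$. For smooth $\mathbf F$, the map $U$ is smooth and is the unique classical solution.
\end{thm}

\begin{thm}\label{drift}
Let $d\ge3$ and $1<q<\infty$.
\begin{enumerate}[(i)]
\item For every $g\in G$ there is a compact set $G_0\subseteq G$ such that the following holds. For each $\eps>0$ there are smooth admissible data with $\|\mathbf F-U_*[0]\|_{\Bes_q(\B_2)}<\eps$ whose solution is smooth on $\mathcal C_{1,0}$ and satisfies
\[
\lim_{t\nearrow1}\|\mathbf D^{1,0}_g(t)\|_{\Hil^s}=0\ \text{ for all }s,\qquad
\sup_{0\le t<1}\inf_{g'\in G_0}\|\mathbf D^{1,0}_{g'}(t)\|_{\Bes_q}<\eps .
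\]
\item For each $\eps>0$ there are admissible data with $\|\mathbf F-U_*[0]\|_{\Bes_q(\B_2)}<\eps$ and a wave map on $\mathcal C_{1,0}$ with these data such that
\[
\liminf_{t\nearrow1}\|\mathbf D_g^{1,0}(t)\|_{\Bes_q}=0\quad\text{for every }g\in G .
\]
It is a limit of smooth wave maps in $\Bes_q$, locally uniformly in $t\in[0,1)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{false}
Theorem \ref{main} is false with $\Bes$ replaced by $\Bes_q$, $q>1$, and in particular by $\Hil^{d/2}$. This remains so if only smooth data are considered and $C\eps$ in \eqref{stab} is replaced by any quantity that tends to $0$ with $\eps$.
\end{cor}

We add a few comments.
\begin{itemize}
\item For nonsmooth data, Eq.~\eqref{wm} is understood in the sense of distributions. The solution in Theorem \ref{main} is the one given by the local theory of Lemma \ref{local}.
\item Theorem \ref{main} contains \cite[Theorem 1.1]{DM} and extends it to all real $k>\frac d2$. Even for large $k$, smallness is needed only in the critical norm.
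\item By Theorem \ref{drift}(ii), a rough perturbation that is small in $\Hil^{d/2}$ need not have a limiting profile at all. We do not decide whether every \emph{smooth} perturbation that is small in $\Hil^{d/2}$ converges to some, possibly distant, $U_g^{T,X}$.
\end{itemize}

\subsection{Related results}
The closest work is \cite{DM}. Its linear decay theorem, which rests on the mode stability results \cite{WKD,DM2}, is our only spectral input. For corotational maps, stability of $U_*$ was observed numerically in \cite{BCT} and proved in \cite{Don,DSA,CDX,CDG,ChDG,Glo}. Regions beyond the backward cone are treated in \cite{BDS,DO,KK}. Donninger and Wallauch \cite{DW1,DW2} proved corotational stability in $\Hil^{d/2}$, in a Strichartz sense, for $d=3,4$. This is consistent with Theorem \ref{drift}, which is driven by modes that are not corotational.

Small-data well-posedness in the critical Besov space is due to Tataru \cite{Tat1,Tat2}, and global regularity for small data in the critical Sobolev space is due to Tao \cite{Tao}. We use the version of Tataru's estimates obtained by Candy and Herr \cite{CH} in the atomic space $U^2$ of \cite{KT}. Drift along a family of solitons under perturbations of critical size is known for other geometric flows \cite{GNT,BT}. The role of a regularity threshold at the past lightcone of a self-similar singularity is studied in \cite{Sin} for linear waves on naked singularity spacetimes.

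\subsection{Similarity coordinates}
From now on the singularity is placed at the origin. We work in
\[
K=\{-1\le t<0,\ |x|\le|t|\},\qquad \tau=-\log|t|,\qquad \xi=x/|t| .
\]
For a function $w$ on $K$ we write $w(\tau)=w(t,|t|\cdot)$ and $\w(\tau)=(w,|t|\pd_tw)(t,|t|\cdot)$. These are functions on $\B$, and $\bU_g$ is independent of $\tau$. The boosts $Z_j=t\pd_j+x_j\pd_t$ commute with $\Box=\pd_t^2-\Delta$. In terms of $\w=(w_1,w_2)$ they read $Z_jw=-\pd_{\xi_j}w_1+\xi_jw_2$.

\subsection{Symmetries}
Translations and the group $G$ generate spaces $\mathcal J_1$ and $\mathcal J_0$ of Jacobi fields along $U_g$. These are homogeneous of degree $-1$ and $0$, and the dimensions are $d+1$ and $d_*=\frac{d(d+3)}2$. For $g=\id$, a basis of $\mathcal J_0$ in the stereographic chart is
\[
(d-|\xi|^2)e_j,\qquad \xi_ie_j-\xi_je_i\ \ (i<j),\qquad |\xi|^2e_j-d\xi_j\xi ,
\]
see \cite[Section 2.6]{DM}. On $|\xi|=1$ these are linearly independent spherical harmonics of degrees $0,1,2$. Lorentz transformations preserve the lightcone, so for every $g$
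\begin{equation}\label{trace}
\text{no nonzero element of $\mathcal J_0$ vanishes identically on $|\xi|=1$.}
\end{equation}
We identify $\R^{d_*}$ with a complement of the Lie algebra of the stabilizer of $U_\id$. Given $g_0\in G$, put $g(\Theta)=g_0\exp\Theta$. The map $\Theta\mapsto U_{g(\Theta)}$ is injective near $0$. For $g$ near $g_0$ we have $U_g=U_{g(\Theta)}$ with $\Theta$ depending smoothly on $g$.

\subsection{Intrinsic formulation}
Let $\Psi^{-1}(w)=(2w,1-|w|^2)/(1+|w|^2)$ be the inverse stereographic projection. We combine it with a moving frame, a device familiar from \cite{SS}. For a smooth $SO(d+1)$-valued function $R$, the ansatz $U=R\Psi^{-1}(w)$ turns Eq.~\eqref{wm} into
\begin{equation}\label{frame}
\Box w=\Gamma(w)(\pd^\mu w,\pd_\mu w)+M(w)R^{-1}\big[2\pd^\mu R\,D\Psi^{-1}(w)\pd_\mu w+\pd^\mu\pd_\mu R\,\Psi^{-1}(w)\big].
\end{equation}
Here $M(w)=\frac14(1+|w|^2)^2D\Psi^{-1}(w)^\top$, and the Christoffel symbols $\Gamma$ are rational with $\Gamma(0)=0$. If $Re_{d+1}$ is a wave map, then $w=0$ is a solution and the linearization is the Jacobi equation
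\begin{equation}\label{jacobi}
D^\mu D_\mu w+Qw=0,\qquad D_\mu=\pd_\mu+A_\mu .
\end{equation}
The matrix $A_\mu$ is the upper left $d\times d$ block of $R^{-1}\pd_\mu R$, hence antisymmetric, and $Q$ is symmetric.

For $U_g$ we choose a smooth frame $R=R_g(\xi)$ with $R_ge_{d+1}=U_g$, depending locally smoothly on $g$. We call $w$ the representation of $U$ in the \emph{chart at $g$}. Since $x^\mu\pd_\mu R_g=0$,
\begin{equation}\label{boost}
x^\mu A_\mu=0,\qquad \pd^\mu R_g\,\pd_\mu=t^{-1}\pd^jR_g\,Z_j .
\end{equation}
Thus Eq.~\eqref{jacobi} takes the form $\cP w=0$, where
\[
\cP=t^2\Box-a^j(\xi)Z_j-b(\xi)
\]
with smooth matrices $a^j=a^j_g$ and $b=b_g$.

\subsection{Notation}
We fix a linear extension operator $\mathsf E$ from $\B$ to $\R^d$ that is bounded on all $H^r$, $r\ge0$, and hence on $B^r_{2,q}$, $r>0$. On functions on $K$ it acts in the variable $\xi$. Littlewood--Paley pieces in $x$ are denoted by $u_\lambda$, $\lambda\in2^{\mathbb Z}$. We put $\Bes^\alpha=B^{d/2+\alpha}_{2,1}\times B_{2,1}^{d/2-1+\alpha}$ and $I_n=[n-1,n+1]\cap[0,\infty)$. We fix smooth cutoffs as follows: $\zeta\in C_c^\infty(-1,1)$ with $\sum_n\zeta(\cdot-n)=1$; $\eta$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$; and $\chi\in C_c^\infty(\B_7)$ with $\chi=1$ on $\B_6$. Finally,
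\[
p=\tfrac{2(d+1)}{d-1},\qquad \A=B^{d/p}_{p,1}(\B).
\]

\subsection{Outline of the proof}
\begin{itemize}
\item The antisymmetry of $A_\mu$ shows that the essential growth bound of the linear flow on $\Hil^s$ is at most $\frac d2-s$. This transfers the spectral information of \cite{DM} to low regularity.
\item At $s=\frac d2$ there is no spectral gap, because waves can travel along the lightcone for a long time. However, the first-order part of $\cP$ contains only boosts, which are small on such waves. This gives an estimate that is square summable over the scales $|t|\simeq e^{-n}$, in the spirit of Kato smoothing \cite{Kat}. Square summability is exactly what the space $U^2$ requires.
\item A wave of frequency $\lambda$ changes the parameter $g$ at the time $|t|\simeq\lambda^{-1}$. We therefore modulate $g$, and the $\ell^1$ structure of $\Bes$ makes the changes summable. The blowup point is selected by Brouwer's theorem, as in \cite{DM}.
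\item Conversely, a pulse of critical size $1/N$ on the lightcone moves $g$ by about $1/N$ in any desired direction. Together, $N$ pulses at widely separated frequencies have size $N^{1/q-1}$ in $\Bes_q$. This gives Theorem \ref{drift}.
\end{itemize}

\section{Linear stability}

In this section $g\in G$ is arbitrary, and constants may depend on it. By the energy inequality and finite speed of propagation, the equation $\cP w=0$ defines a semigroup $\bS(\tau)$ on $\Hil^s$, $s\ge1$, and by interpolation on $\Bes$. A source $F=\cP w$ enters Duhamel's formula as $(0,F)$.

\subsection{Decay at high regularity}
The following is contained in \cite[Proposition 2.4, Lemma 2.3, Theorem 2.2]{DM}. The change of chart only multiplies Jacobi fields by a smooth invertible matrix function of $\xi$.

\begin{thm}[Donninger--Moscatelli]\label{DMthm}
Let $g=\id$ and let $k\ge k_0(d)$ be an integer. There is $\omega>0$ such that every smooth solution of $\cP w=0$ on $K$ has the form $w=\phi^1+\phi^0+r$ with $\phi^j\in\mathcal J_j$ and $\|\mathbf r(\tau)\|_{\Hil^k}\le C_we^{-\omega\tau}$.
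\end{thm}

We fix one large $k$ and assume $\omega\le\frac14$. Sobolev embedding and the equation give
\begin{equation}\label{pointwise}
|\pd_{t,x}^\beta r|\le C_w|t|^{\omega-|\beta|}\quad\text{on }K,\qquad|\beta|\le d+2 .
\end{equation}
A Lorentz transformation maps a neighborhood of the tip in $K$ to another one, and it changes $|t|$ there by a bounded factor. Hence the decomposition and \eqref{pointwise} hold for every $g$. For smooth data we define $\bP_j\w(0):=\boldsymbol\phi^j(0)$, and we put $\bP^-=\bP_1$ and $\bP^+=\bP_1+\bP_0$.

\subsection{Growth bounds at low regularity}
The next two statements form a quasi-compactness argument of the kind used in \cite{Hen}.

\begin{lem}\label{split}
For $s\ge1$ there is $C_s$ such that, for every $\tau>0$, $\bS(\tau)$ is the sum of an operator of norm at most $C_se^{(d/2-s)\tau}$ on $\Hil^s$ and a bounded finite-rank operator $\Hil^1\to\Hil^s$.
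\end{lem}

\begin{proof}
Let $k\ge1$ be an integer, $w$ a smooth solution, and $v=\pd_x^\beta w$ with $|\beta|=k-1$. Since $A_\mu$ is antisymmetric,
\[
\tfrac12\pd_t\sum_\mu|D_\mu v|^2=\pd^j(D_0v\cdot D_jv)-D_0v\cdot D^\mu D_\mu v+D^jv\cdot[D_0,D_j]v .
\]
The expression $D^\mu D_\mu v$ contains at most $k-1$ derivatives of $w$, of which at most one is a time derivative. The flux through the lightcone has a favorable sign. Integrating and rescaling, we get
\[
\|\bS(\tau)\f\|_{\Hil^k}\le C_ke^{(d/2-k)\tau}\|\f\|_{\Hil^k}+C_{k,\tau}\Big([\bS(\tau)\f]_k+\int_0^\tau[\bS(\tau')\f]_k\,d\tau'\Big),
\]
where $[\f]_k=\|\f\|_{\Hil^{k-1}}$ for $k\ge2$ and $[\f]_1=\|f_1\|_{L^2}$. By Rellich's theorem, the last term tends to $0$ along weakly null sequences in $\Hil^k$.

Now fix $k>s$. The embedding $\Hil^k\subseteq\Hil^1$ is compact and dense, so there is a basis that is orthogonal in both spaces. Let $\Pi_N$ be the projection that removes the first $N$ basis vectors. For large $N$ we have $\|\bS(\tau)\Pi_N\|_{\Hil^j\to\Hil^j}\le2C_je^{(d/2-j)\tau}$ for $j=1$ and $j=k$. Interpolation gives the bound on $\Hil^s$, and $\bS(\tau)(\bI-\Pi_N)$ is the finite-rank part.
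\end{proof}

Call $(s,\gamma)$ \emph{allowed} if $1\le s\le\frac d2+2$, $\gamma\in(-1,\omega)\setminus\{0\}$ and $\gamma<s-\frac d2$.

\begin{prop}\label{dich}
Let $(s,\gamma)$ be allowed and let $\pm$ be the sign of $\gamma$. Then $\bP^\pm$ extends to a bounded projection on $\Hil^s$ that commutes with $\bS(\tau)$, and $\|\bS(\tau)(\bI-\bP^\pm)\|_{\Hil^s\to\Hil^s}\lesssim e^{-\gamma\tau}$.
\end{prop}

\begin{proof}
By Lemma \ref{split}, the essential spectral radius of $\bS(1)$ is at most $e^{d/2-s}$. Choose $\rho$ with $\max\{e^{d/2-s},e^{-\omega}\}<\rho<e^{-\gamma}$ such that the circle $|z|=\rho$ misses the spectrum, and with $\rho>1$ if $\gamma<0$. The Riesz projection $\mathbf Q$ for $|z|>\rho$ has finite rank. It annihilates the remainders $\mathbf r(0)$, since their orbits are $O(e^{-\omega\tau})$ by \eqref{pointwise}. The data in $\mathcal J_j$ are eigenvectors with eigenvalue $e^j$. Hence $\mathbf Q=\bP^\pm$ on the dense set of smooth data, and the spectral radius formula gives the bound.
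\end{proof}

For a source $F$ defined for $\tau\in\R$, let $z=\cG^\pm F$ be the solution of $\cP z=F$ given by
\[
\mathbf z(\tau)=\int_{-\infty}^\tau\bS(\tau-\tau')(\bI-\bP^\pm)(0,F(\tau'))\,d\tau'-\int_\tau^\infty\bS(\tau-\tau')\bP^\pm(0,F(\tau'))\,d\tau' .
\]
For allowed $(s,\gamma)$ with $\pm\gamma>0$, Proposition \ref{dich} yields
\begin{equation}\label{green}
\|\mathbf z(\tau)\|_{\Hil^s}\lesssim\int_\R e^{-\gamma(\tau-\tau')}\|F(\tau')\|_{H^{s-1}}\,d\tau' .
\end{equation}
The set of allowed $\gamma$ is open. Hence $\cG^\pm$ preserves the property of being $O(e^{-\gamma\tau})$ on $\R$, and a solution of $\cP z=0$ with this property vanishes.

We now fix
\[
0<\sigma<\min\{\tfrac\omega2,\tfrac1{d+1}\},\qquad s_\pm=\tfrac d2\pm\sigma,\qquad\alpha_*=\tfrac\sigma2 .
\]
Then $\sigma<\frac1p$, and $(s_\pm,\pm\sigma-\frac\sigma2)$ is allowed. The pair $(s_\pm,\pm\sigma+\frac\sigma2)$ is not allowed, but it can be used for sources that contain a boost.

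\begin{lem}\label{gain}
Let $c(\tau,\xi)$ vanish for $\tau\notin I_m$ and have total variation at most $1$ as a function of $\tau\in\R$ with values in $C^{d+2}(\overline\B)$. Let $\mathbf v\in C(I_m,\Hil^{s_\pm})$. Then $z=\cG^\pm(cZ_jv)$ satisfies
\[
\|\mathbf z(\tau)\|_{\Hil^{s_\pm}}\lesssim e^{-(\pm\sigma+\sigma/2)(\tau-m)}\sup_{I_m}\|\mathbf v\|_{\Hil^{s_\pm}} .
\]
\end{lem}

\begin{proof}
By approximation and \eqref{green} we may assume that $c$ and $v$ are smooth. From $[\Box,Z_j]=0$ we get $\cP Z_j=(Z_j+2\xi_j)\cP+\mathcal Q_j$, where $\mathcal Q_j$ is a first-order operator in $(\pd_\tau,\pd_\xi)$ with smooth coefficients depending only on $\xi$. With $y=\cG^\pm(cv)$ it follows that
\[
z=Z_jy-\cG^\pm\big[(Z_jc)v+2\xi_jcv+\mathcal Q_jy\big].
\]
Indeed, both sides solve the same equation and are $O(e^{-(\pm\sigma-\sigma/2)\tau})$ in $\Hil^{s_\pm}$. The sources $cv$ and $(Z_jc)v$ are controlled in $L^1_\tau H^{s_\pm}$, and $\|\mathcal Q_jy\|_{H^{s_\pm}}\lesssim\|\mathbf y\|_{\Hil^{s_\pm+1}}$. So we can apply \eqref{green} twice at the level $s_\pm+1$, where $\gamma=\pm\sigma+\frac\sigma2$ is allowed. Finally, the data of $Z_jy$ are bounded in $\Hil^{s_\pm}$ by $\|\mathbf y\|_{\Hil^{s_\pm+1}}+\|cv\|_{H^{s_\pm-1}}$.
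\end{proof}

\subsection{Function spaces}
Let $H$ be a Hilbert space. A $U^2(H)$-atom is a step function $\sum_i1_{J_i}h_i$ on $[-1,0]$ with $\sum_i\|h_i\|_H^2\le1$. The $U^2(H)$-norm of a function is the infimum of $\sum|c_k|$ over its representations as $\sum c_ka_k$ with atoms $a_k$. Let $\mathbf W(t)$ be the free wave propagator. For functions on $[-1,0]\times\R^d$, $0\le\alpha\le\alpha_*$ and $s>\frac d2$, put
\begin{gather*}
\|u\|_{\cS^r}=\|\mathbf W(-t)u[t]\|_{U^2(\dot H^r\times\dot H^{r-1})},\qquad
\|u\|_{\X^\alpha}=\sum_\lambda(1+\lambda)^\alpha\|u_\lambda\|_{\cS^{d/2}},\\
\|u\|_{\X_s}=\|u\|_{\X^0}+\Big(\sum_\lambda\|u_\lambda\|_{\cS^s}^2\Big)^{1/2},\qquad
\|u\|_{\Y^\alpha}=\|u\|_{\X^\alpha}+\int_0^\infty e^{\alpha\tau}\|u(\tau)\|_\A\,d\tau .
\end{gather*}
Let $\X=\X^0$ be the closure of the set of functions of finite norm with $\Box u_\lambda\in L^1L^2$ for all $\lambda$. The other spaces consist of the elements of $\X$ with finite norm. Elements of $\X$ are bounded and continuous. The standard estimates
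\begin{equation}\label{U2}
\sup_t\|u[t]\|_{\dot H^r\times\dot H^{r-1}}\le\|u\|_{\cS^r}\lesssim\|u[t_0]\|_{\dot H^r\times\dot H^{r-1}}+\|\Box u\|_{L^1\dot H^{r-1}},\qquad
\|u\|_{L^p_{t,x}}\lesssim\|u\|_{\cS^{1/2}}
\end{equation}
hold, the last one being Strichartz's inequality \cite{Str} applied to atoms. If the functions $v_n$ are supported in disjoint time intervals, then
\begin{equation}\label{square}
\Big\|\sum_nv_n\Big\|_{\cS^r}^2\le\sum_n\|v_n\|_{\cS^r}^2 .
\end{equation}
This is clear for multiples of atoms. In general, write each summand as a multiple of a convex combination of atoms and average over the product of these combinations.

Let $\Box^{-1}$ denote the solution operator with zero data at $t=-1$. We use the following result from \cite[(1.3), Theorem 2.2, Section 2.3]{CH}, restricted to our time interval.

\begin{thm}[Candy--Herr]\label{CHthm}
The bilinear maps $(u,v)\mapsto uv$ and $(u,v)\mapsto\Box^{-1}(u\Box v)$ are bounded from $\X\times\X$ to $\X$.
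\end{thm}

Next we relate these spaces to similarity coordinates. With $\Lambda=\lambda e^{-\tau}$, scaling and Bernstein's inequality give $\|\mathbf u_\lambda(\tau)-(u_\lambda(0,0),0)\|_{\Bes^\alpha}\lesssim\min\{\Lambda,\Lambda^\alpha\}\|u_\lambda\|_{\cS^{d/2}}$. Every $w\in\Y^0$ satisfies $w(0,0)=0$, since $\A\subseteq C(\overline\B)$. Summing over $\lambda$, we obtain
\begin{equation}\label{decay}
\|\w(\tau)\|_{\Bes^\alpha}\lesssim e^{-\alpha\tau}\|w\|_{\Y^\alpha},\qquad\lim_{\tau\to\infty}\|\w(\tau)\|_\Bes=0 .
\end{equation}
Conversely, \eqref{U2} and scaling give
\begin{equation}\label{source}
\big\|\big(\mathbf W(t+1)\mathsf E\f\big)_1+\Box^{-1}(t^{-2}\mathsf EF)\big\|_{\X^\alpha}\lesssim\|\f\|_{\Bes^\alpha}+\int_0^\infty e^{\alpha\tau}\|F(\tau)\|_{B_{2,1}^{d/2-1+\alpha}}\,d\tau .
\end{equation}

\begin{lem}\label{glue}
For a function $z$ on $K$ put $N_n^\pm(z)=\sup_{I_n}\|\mathbf z\|_{\Hil^{s_\pm}}+\int_{I_n}\|t^2\Box z\|_{H^{s_\pm-1}}d\tau$. Suppose that, for some $\ell\ge0$ and both signs,
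\begin{equation}\label{twosided}
\sum_{n\ge0}e^{\pm2\sigma(n-\ell)}N_n^\pm(z)^2\lesssim1 .
\end{equation}
Then $z$ has an extension, depending linearly on $z$, with $\|z\|_{\Y^\alpha}\lesssim e^{\alpha\ell}$.
\end{lem}

\begin{proof}
For $\tau\in I_n$ let $v_n$ solve $t^2\Box v_n=\mathsf E(t^2\Box z)$ on $\R^d$, with data $\mathsf E\mathbf z$ at the left endpoint of $I_n$. Then $v_n=z$ in $K$, so $v=\sum_n\zeta(\tau-n)v_n$ extends $z$. The energy inequality, \eqref{U2} and scaling give $\|\zeta(\tau-n)v_n\|_{\cS^{s_\pm}}\lesssim e^{\pm\sigma n}N_n^\pm(z)$. Applying \eqref{square} to even and odd $n$ separately, we find $\|v\|_{\cS^{s_\pm}}\lesssim e^{\pm\sigma\ell}$. Hence $\|v_\lambda\|_{\cS^{d/2}}\lesssim e^{-\sigma|\ell-\log\lambda|}$, which gives the $\X^\alpha$-bound. Since $\frac dp+\frac12=\frac d2-\frac1p<s_-$, Strichartz's inequality for $v_n$ gives
\[
\int_{I_n}\|z\|_\A\,d\tau\lesssim\min_\pm N_n^\pm(z)\lesssim e^{-\sigma|n-\ell|}.\qedhere
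\]
\end{proof}

\subsection{Waves near the lightcone}
For dyadic $\lambda$ put $\ell=\ell(\lambda)=\max\{0,\lceil\log\lambda\rceil\}$. The next lemma isolates the part of a wave that is still in the cone at time $\tau=n$. Boosts are small on this part at all earlier times.

\begin{lem}\label{life}
Let $\lambda\ge1$ and $\|v_\lambda\|_{\cS^{d/2}}\le1$. There are free waves $\phi_n$ and numbers $\kappa_n\ge0$, $n\ge0$, with $\sum\kappa_n^2\lesssim1$, such that for $0\le m\le\min\{n,\ell\}$ and $\tau\in I_m$,
\[
e^{\pm\sigma(m-\ell)}\|\mathbf v_\lambda(\tau)-\boldsymbol\phi_n(\tau)\|_{\Hil^{s_\pm}}\lesssim\sum_{i=m}^n\kappa_i,\qquad
e^{\pm\sigma(m-\ell)}\|Z_j\phi_n(\tau)\|_{H^{s_\pm-1}}\lesssim e^{m-n}\kappa_n .
\]
\end{lem}

\begin{proof}
Write $\nabla\f=(\nabla f_1,f_2)$ and
\begin{equation}\label{semi}
|f|_\lambda^2=\lambda^{d-2}\sum_{|\beta|\le d}\lambda^{-2|\beta|}\|\pd^\beta f\|_{L^2(\R^d)}^2 .
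\end{equation}
For a free wave $\phi$ with $\phi[0]=\f$ we have $|\nabla\phi[t]|_\lambda=|\nabla\f|_\lambda$. Moreover, $Z_j\phi$ is the free wave with data $(x_jf_2,\operatorname{div}(x_j\nabla f_1))$ at $t=0$, so $|Z_j\phi(t,\cdot)|_\lambda\lesssim|x_j\nabla\f|_\lambda$. For $\tau\in I_m$ and $m\le\ell$ we have $\lambda|t|\simeq e^{\ell-m}\ge1$. Scaling and Hardy's inequality therefore give
\begin{equation}\label{freebd}
e^{\pm\sigma(m-\ell)}\|\boldsymbol\phi(\tau)\|_{\Hil^{s_\pm}}\lesssim|\nabla\f|_\lambda,\qquad
e^{\pm\sigma(m-\ell)}\|Z_j\phi(\tau)\|_{H^{s_\pm-1}}\lesssim e^m|x_j\nabla\f|_\lambda .
\end{equation}
Let $\mathbf h(t)=\mathbf W(-t)v_\lambda[t]$, $t_n=-e^{-n}$ and $\chi_n=\chi(e^n\cdot)$. For $n>\ell$ put $\phi_n=0$ and $\kappa_n=0$. For $n\le\ell$ define $\phi_n[0]=\chi_n\mathbf h(t_n)$ and
\[
\kappa_n=\sup_{\tau\in I_n}\big|\nabla\big(\chi_n(\mathbf h(t)-\mathbf h(t_n))\big)\big|_\lambda+\big|\nabla(\phi_n[0]-\phi_{n+1}[0])\big|_\lambda+e^n\sum_j\big|x_j\nabla\phi_n[0]\big|_\lambda .
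\]
By finite speed of propagation, $v_\lambda[t]=\mathbf W(t)\chi_m\mathbf h(t)$ on $\B_{|t|}$ for $\tau\in I_m$. Both estimates now follow from \eqref{freebd} and telescoping.

It remains to sum $\kappa_n^2$. Put
\[
\rho[\f]=\lambda^d\sum_{|\beta|\le d+1}\lambda^{-2|\beta|}\big(|\pd^\beta f_1|^2+\lambda^{-2}|\pd^\beta f_2|^2\big),\qquad
\vartheta_n(x)=e^{2n}(|x|+\lambda^{-1})^21_{|x|\le7e^{-n}} .
\]
Then $\sum_{n\le\ell}\vartheta_n\lesssim1$. Also $\vartheta_n\gtrsim1$ on the support of $\chi_n-\chi_{n+1}$, and $\vartheta_\ell\gtrsim1$ on the support of $\chi_\ell$. Since $e^n\lesssim\lambda$, the Leibniz rule gives
\[
\kappa_n^2\lesssim\sup_{\tau\in I_n}\int\rho[\mathbf h(t)-\mathbf h(t_n)]\,dx+\int\vartheta_n\,\rho[\mathbf h(t_n)]\,dx .
\]
The square root of the sum over $n$ of the right-hand side is a seminorm of $\mathbf h$. So it suffices to bound it for an atom $\sum1_{J_i}\mathbf h_i$ localized at frequency $\simeq\lambda$, for which $\sum_i\int\rho[\mathbf h_i]\lesssim1$. The second terms are summable because $\sum\vartheta_n\lesssim1$. The first term vanishes unless $I_n$ contains a jump, and each $\mathbf h_i$ contributes to it for a bounded number of $n$.
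\end{proof}

\subsection{The linear estimate at critical regularity}
Let $g=g_0$, and let $\psi_1,\dots,\psi_{d_*}$ be the basis of $\mathcal J_0$ that represents $\pd_{\Theta^a}U_{g(\Theta)}|_{\Theta=0}$ in the chart at $g_0$. For curves $\Theta:[0,\infty)\to\R^{d_*}$ with $\Theta(0)=\Theta'(0)=0$, and for matrix coefficients $c=(c^j(\tau,\xi))$, put
\[
\|(w,\Theta)\|_\alpha=\|w\|_{\Y^\alpha}+\int_0^\infty e^{\alpha\tau}(|\Theta'|+|\Theta''|)\,d\tau,\qquad
\|c\|_{BV}=\|c(0)\|_{C^{d+2}}+\int_0^\infty\|\pd_\tau c\|_{C^{d+2}}\,d\tau .
\]

\begin{thm}\label{linear}
For $u,v\in\X$ and $\|c\|_{BV}<\infty$ there are $(w,\Theta)$ and $\p\in\rg\bP_1$ with
\[
\cP(w+\Theta\cdot\psi)=t^2\Box u+c^jZ_jv\quad\text{in }K,\qquad\w(0)=\mathbf u(0)+\p,
\]
such that, for $0\le\alpha\le\alpha_*$,
\[
\|(w,\Theta)\|_\alpha+\|\p\|_\Bes\lesssim\|u\|_{\X^\alpha}+\|c\|_{BV}\|v\|_{\X^\alpha} .
\]
The triple $\mathcal L(u,c,v):=(w,\Theta,\p)$ is the sum of a linear function of $u$ and a bilinear function of $(c,v)$.
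\end{thm}

\begin{proof}
We construct the solution for each pair $(u_\lambda,v_\lambda)$ and sum. So assume that $\|u_\lambda\|_{\cS^{d/2}}$, $\|v_\lambda\|_{\cS^{d/2}}$ and $\|c\|_{BV}$ are at most $1$. We must obtain the bound $O(e^{\alpha\ell})$.

\emph{Step 1: the value at the tip.} Put $\tilde u=u_\lambda-\eta(\tau-\ell)\chi(e^\ell x)u_\lambda(0,0)$. It has the same data as $u_\lambda$ at $\tau=0$, and $\|\tilde u\|_{\X^\alpha}\lesssim e^{\alpha\ell}$. For $\tau\ge\ell$, Bernstein's inequality shows that $\tilde u$, $Z_ju_\lambda$ and $Z_jv_\lambda$ are $O(e^{\ell-\tau})$ in every $H^k(\B)$. For $\tau\le\ell$ we use \eqref{U2} and scaling. Together these give
\[
\|\tilde u(\tau)\|_{H^{(d-1)/2}}\lesssim e^{-|\tau-\ell|/2},\qquad\int_{I_n}\|\tilde u\|_\A\,d\tau\lesssim e^{-|n-\ell|/p},
\]
so $\|\tilde u\|_{\Y^\alpha}\lesssim e^{\alpha\ell}$. In $K$ we have $t^2\Box u_\lambda-\cP\tilde u=a^jZ_ju_\lambda+F^\flat$, where
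\begin{equation}\label{regular}
F^\flat=b\tilde u+(t^2\Box-a^jZ_j)[\eta(\tau-\ell)u_\lambda(0,0)],\qquad\|F^\flat(\tau)\|_{H^{(d-1)/2}}\lesssim e^{-|\tau-\ell|/2}.
\end{equation}
It remains to treat the source $F=1_{\tau>0}(F^\flat+a^jZ_ju_\lambda+c^jZ_jv_\lambda)$.

\emph{Step 2: summation over scales.} We claim that $z^\pm=\cG^\pm F$ satisfies \eqref{twosided} with the sign $\pm$.

Consider first a source that obeys the bound in \eqref{regular}. Apply \eqref{green} with $s=\frac{d+1}2$, once with $\gamma=\pm\sigma+\frac\sigma2$ and once with $\gamma=\pm\sigma-\frac\sigma2$. This bounds its contribution to $e^{\pm\sigma(n-\ell)}N_n^\pm$ by $e^{-\sigma|n-\ell|/2}$. This covers $F^\flat$, any part of $F$ supported in $\tau\ge\ell$, and all of $F$ if $\lambda<1$.

The two boost terms have the same form. It therefore suffices to consider $\lambda\ge1$ and
\[
\sum_{m=0}^\ell F_m,\qquad F_m=c_m^jZ_jv_\lambda,\qquad c_m^j=1_{\tau>0}\,\zeta(\tau-m)c^j .
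\]
Lemma \ref{life} with $n=m$ gives $e^{\pm\sigma(m-\ell)}\|F_m(\tau)\|_{H^{s_\pm-1}}\lesssim\kappa_m$. Let $z_m=\cG^\pm F_m$ and $\tau\in I_n$. For $m>n$, \eqref{green} with $\gamma=\pm\sigma-\frac\sigma2$ gives
\[
e^{\pm\sigma(n-\ell)}\|\mathbf z_m(\tau)\|_{\Hil^{s_\pm}}\lesssim e^{-\sigma(m-n)/2}\kappa_m .
\]
For $m\le n$ write $F_m=c_m^jZ_j(v_\lambda-\phi_n)+c^j_mZ_j\phi_n$. We apply Lemma \ref{gain} to the first term, and \eqref{green} with the same $\gamma$ to the second. By Lemma \ref{life},
\[
e^{\pm\sigma(n-\ell)}\|\mathbf z_m(\tau)\|_{\Hil^{s_\pm}}\lesssim e^{-\sigma(n-m)/2}\sum_{i=m}^n\kappa_i+e^{-(1-\sigma/2)(n-m)}\kappa_n .
\]
The sum over all $m$ is $\lesssim\sum_ie^{-\sigma|n-i|/2}\kappa_i$, which is square summable in $n$. The second part of $N^\pm_n$ is controlled by $t^2\Box z^\pm=F+(a^jZ_j+b)z^\pm$. This proves the claim.

\emph{Step 3: modulation.} By the definition of $\cG^\pm$ we have $z^--z^+=\theta\cdot\psi$ for a constant $\theta\in\R^{d_*}$. The terms with $n=\ell$ in Step 2 show that $|\theta|\lesssim1$. Put $\Theta(\tau)=\eta(\tau-\ell)\theta$ and
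\[
z=z^--\Theta\cdot\psi=z^++(\theta-\Theta)\cdot\psi .
\]
Since $\Theta=0$ for $\tau\le\ell$, the first expression satisfies \eqref{twosided} with the sign $-$. Since $\Theta=\theta$ for $\tau\ge\ell+1$, the second satisfies it with the sign $+$. Extend $z$ by Lemma \ref{glue} and put $w=\tilde u+z$. Finally, $\p:=\mathbf z^-(0)$ lies in $\rg\bP_1$ because $F$ vanishes for $\tau<0$, and it is bounded by Step 2.
\end{proof}

Suppose that $\Box u=0$ and $c=0$. Then $\bS(\tau)(\mathbf u(0)+\p)$ converges to $\Theta(\infty)\cdot\boldsymbol\psi$, by \eqref{decay}. Consequently
\begin{equation}\label{linpart}
\p=-\bP_1\mathbf u(0),\qquad\text{and}\qquad\Theta(\infty)\cdot\boldsymbol\psi=\bP_0\mathbf u(0)\ \text{ if $\mathbf u(0)$ is smooth.}
\end{equation}

\section{Nonlinear stability}

We fix $g_0\in G$. Theorem \ref{main} uses only $g_0=\id$, but Theorem \ref{drift} needs the general case.

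\subsection{Properties of the nonlinearity}
We insert the modulated frame $R=R_{g(\Theta(\tau))}(\xi)$ into Eq.~\eqref{frame}. To first order in $(w,\Theta)$, the map $U$ depends only on $w+\Theta\cdot\psi$. Using \eqref{boost}, we obtain
\begin{equation}\label{modeq}
\cP(w+\Theta\cdot\psi)=t^2\Gamma(w)(\pd^\mu w,\pd_\mu w)+c^j(\Theta)Z_jw+\mathcal R(w,\Theta),\qquad c^j(\Theta)=a^j_{g(\Theta)}-a^j_{g_0} .
\end{equation}
Since $w=0$ is a solution whenever $\Theta$ is constant, Taylor's formula shows that $\mathcal R$ is a finite sum of terms
\begin{equation}\label{terms}
k(\Theta,\xi)\,r(w)\,y_1y_2 .
\end{equation}
Here $k$ is smooth, $r$ is analytic near $0$, $y_1$ is a component of $(w,\Theta',\Theta'')$, and $y_2$ is a component of $(w,\Theta,\Theta',|t|\pd_\mu w)$.

Given a norm $\|\cdot\|$ and a stronger norm $\|\cdot\|_*$, we call a map $\mathcal N$ \emph{tame} if $\mathcal N(0)=0$ and
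\[
\|\mathcal N(x)-\mathcal N(\tilde x)\|_*\lesssim(\|x\|+\|\tilde x\|)\|x-\tilde x\|_*+(\|x\|_*+\|\tilde x\|_*)\|x-\tilde x\|
\]
whenever $\|x\|$ and $\|\tilde x\|$ are small, and if the same holds with $\|\cdot\|$ in place of $\|\cdot\|_*$. If $\|x_0\|$ is small, the Picard iteration for $x=x_0+\mathcal N(x)$ then converges in both norms, and $\|x\|_*\lesssim\|x_0\|_*$.

\begin{lem}\label{tame}
The map $\mathcal T(w)=\Box^{-1}[\Gamma(w)(\pd^\mu w,\pd_\mu w)]$ is tame for $(\X,\X^\alpha)$ and for $(\X,\X_s)$, uniformly for $s$ in bounded sets. The map
\[
\mathcal N(w,\Theta)=\mathcal L\big(\mathcal T(w)+\Box^{-1}(t^{-2}\mathsf E\mathcal R(w,\Theta)),\,c(\Theta),\,w\big)
\]
is tame for $(\|\cdot\|_0,\|\cdot\|_\alpha)$, where the component $\p$ is measured in $\Bes$.
\end{lem}

\begin{proof}
Let $\mathsf B$ be one of the maps in Theorem \ref{CHthm}, and apply that theorem to $\mathsf B(u_\lambda,v_\mu)$. The output has frequency $\simeq\max\{\lambda,\mu\}$, unless $\lambda\simeq\mu$, when it has frequency $\lesssim\lambda$. Summation gives $\|\mathsf B(u,v)\|_*\lesssim\|u\|_*\|v\|_\X+\|u\|_\X\|v\|_*$ for the norms of $\X^\alpha$ and $\X_s$. The first claim follows from the power series of $\Gamma$ and the null form identity $2\pd^\mu u\,\pd_\mu v=u\Box v+v\Box u-\Box(uv)$.

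For the second claim we use Theorem \ref{linear} and \eqref{source}. The map $\Theta\mapsto c(\Theta)$ is Lipschitz from $\|\cdot\|_0$ to $\|\cdot\|_{BV}$ and vanishes at $0$. By \eqref{prod1}, a term \eqref{terms} is bounded in $B^{d/2-1+\alpha}_{2,1}$ by $\|y_1\|_\A\|y_2\|_{B_{2,1}^{d/2-1+\alpha}}$. The first factor is integrable in $\tau$, and the second is bounded by \eqref{decay}. If $y_2=|t|\pd_\mu w$, we put the weight $e^{\alpha\tau}$ on $y_2$. Otherwise the second factor is $\lesssim\|(w,\Theta)\|_0$, and we put the weight on $y_1$. Differences are estimated in the same way, one factor at a time, with $k$ and $r$ measured in the algebra $\A$.
\end{proof}

\subsection{Stabilizing the nonlinear evolution}

\begin{prop}\label{manifold}
There is $\delta_0>0$ such that for $\|\f\|_\Bes\le\delta_0$ there exist $\p(\f)\in\rg\bP_1$, $\Theta_\infty(\f)\in\R^{d_*}$ and a wave map $U_\f$ on $K$, with data $\f+\p(\f)$ in the chart at $g_0$, with the following properties.
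\begin{enumerate}[(i)]
\item $\bU_\f(\tau)-\bU_{g(\Theta_\infty(\f))}$ tends to $0$ in $\Bes$, and its norm is $\lesssim e^{-\alpha\tau}\|\f\|_{\Bes^\alpha}$ for $0\le\alpha\le\alpha_*$.
\item $\sup_\tau\|\bU_\f(\tau)-\bU_{\tilde\f}(\tau)\|_\Bes\lesssim\|\f-\tilde\f\|_\Bes$.
\item There is a bounded linear map $\Theta_{\rm lin}$ on $\Bes$, with $\Theta_{\rm lin}(\f)\cdot\boldsymbol\psi=\bP_0\f$ for smooth $\f$, such that $\p+\bP_1$ and $\Theta_\infty-\Theta_{\rm lin}$ vanish at $0$ and have Lipschitz constant $O(\delta)$ on the ball of radius $\delta\le\delta_0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{source} and Lemma \ref{tame} we can solve
\[
(w,\Theta,\p)=\mathcal L\big((\mathbf W(t+1)\mathsf E\f)_1,0,0\big)+\mathcal N(w,\Theta)
\]
by iteration, and $\|(w,\Theta)\|_\alpha\lesssim\|\f\|_{\Bes^\alpha}$. The solution satisfies Eq.~\eqref{modeq} in $K$, so $U_\f=R_{g(\Theta(\tau))}\Psi^{-1}(w)$ is a wave map. It has the stated data because $\Theta(0)=\Theta'(0)=0$. Put $\Theta_\infty=\Theta(\infty)$. As a function of $\f$, the term $\mathcal N(w,\Theta)$ has Lipschitz constant $O(\delta)$. The assertions now follow from \eqref{decay} and \eqref{linpart}.
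\end{proof}

\subsection{Evolution near the blowup solution}
Next we study the equation in a fixed chart, that is, Eq.~\eqref{modeq} with $\Theta\equiv0$. On a truncated cone we use the quotient norms of $\X$ and $\X_s$. The bounds for $\mathcal T$ carry over by finite speed of propagation.

\begin{lem}\label{local}
Let $\tau_0>0$. For small $\|\f\|_\Bes$, the equation in the chart at $g_0$ has a solution on $0\le\tau\le\tau_0$ with data $\f$. It is unique among solutions of small $\X$-norm. Any $\Hil^s$-regularity of the data with $s>\frac d2$ persists, so smooth data give the classical solution. The map $\mathbf N_\tau(\f)=\w(\tau)-\bS(\tau)\f$ satisfies
\[
\|\mathbf N_\tau(\f)-\mathbf N_\tau(\tilde\f)\|_\Bes\lesssim(\|\f\|_\Bes+\|\tilde\f\|_\Bes)\|\f-\tilde\f\|_\Bes .
\]
If $\|\f\|_\Bes$ is small depending also on $s>\frac d2$, then $\|\mathbf N_\tau(\f)\|_{\Hil^s}\lesssim\|\f\|_\Bes\|\f\|_{\Hil^s}$. All constants are locally uniform in $g_0$.
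\end{lem}

\begin{proof}
The solution of $\cP w=t^2\Box u$ with $\w(0)=\mathbf u(0)$ is $w=u+z$, where $\cP z=(a^jZ_j+b)u$ with zero data. By Duhamel's formula, $\Box z$ is bounded in $L^\infty B^{d/2-1}_{2,1}$. So $\|w\|_\X\lesssim_{\tau_0}\|u\|_\X$ by \eqref{U2}, and likewise for $\X_s$. The term $\mathcal T$ is tame by Lemma \ref{tame}, and the contribution of $\mathcal R(w,0)$ is tame by \eqref{prod1} and \eqref{prod2}. Picard iteration gives existence, uniqueness and both estimates. One smallness condition works for all $s\le\frac d2+2$. For larger $s$ we then know that $\pd w$ is bounded, and the classical energy estimates propagate $\Hil^s$-regularity.
\end{proof}

\begin{prop}\label{higher}
After decreasing $\delta_0$, the following holds. If $\f\in\Hil^s$ with $s>\frac d2$ and $0<\alpha<\min\{s-\frac d2,\alpha_*\}$, then
\[
\|\bU_\f(\tau)-\bU_{g(\Theta_\infty(\f))}\|_{\Hil^s}\le Me^{-\alpha\tau}
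\]
for some $M<\infty$. If $\|\f\|_\Bes$ is small depending on $(s,\alpha)$, then $M\lesssim\|\f\|_{\Hil^s}$. If $\f$ is smooth, so is $U_\f$.
\end{prop}

\begin{proof}
In the chart at $g=g(\Theta_\infty)$ the solution is $\tilde w=\Psi(R_g^{-1}R_{g(\Theta(\tau))}\Psi^{-1}(w))$. Rescale any interval $[\tau,\tau+1]$ to $[0,1]$. There $R_g^{-1}R_{g(\Theta(\tau))}$ differs from the identity by $O(\|\f\|_\Bes)$ in $\X$, by \eqref{source}. Since $\X$ is a scale-invariant algebra, $\tilde w=O(\|\f\|_\Bes)$ in $\X$ on this interval. So $\tilde w$ is the solution of Lemma \ref{local} and retains the regularity of its data.

By Lemma \ref{split} at $g$, we can choose $\tau_0$ so large that
\[
\|\bS(\tau_0)\mathbf h\|_{\Hil^s}\le\tfrac14e^{-\alpha\tau_0}\|\mathbf h\|_{\Hil^s}+C\|\mathbf h\|_{\Hil^1}.
\]
This can be done locally uniformly in $g$, because $\bS(\tau_0)$ is norm continuous in $g$. Once $\|\tilde\w(\tau)\|_\Bes$ is small enough, Lemma \ref{local} and Proposition \ref{manifold}(i) give
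\[
\|\tilde\w(\tau+\tau_0)\|_{\Hil^s}\le\tfrac12e^{-\alpha\tau_0}\|\tilde\w(\tau)\|_{\Hil^s}+Ce^{-\alpha\tau}\|\f\|_{\Hil^s},
\]
where we used $\Hil^s\subseteq\Bes^\alpha$. The required smallness holds for all large $\tau$, and for all $\tau\ge0$ if $\|\f\|_\Bes$ is small depending on $(s,\alpha)$. Iteration finishes the proof.
\end{proof}

\begin{lem}\label{unique}
There is $\delta_1>0$ such that two smooth solutions on $K$ coincide if, in the chart at $g_0$, both have $\Bes$-norm at most $\delta_1$ for all $\tau$ and their data differ by an element of $\rg\bP_1$.
\end{lem}

\begin{proof}
Use Proposition \ref{dich} for $(s_\pm,-\frac12)$ and real interpolation to choose $\tau_0\ge2$ with $\|\bS(\tau_0)(\bI-\bP_1)\|_{\Bes\to\Bes}\le\frac14e^{\tau_0}$. Let $\mathbf z_n$ be the difference of the solutions at time $n\tau_0$. If $\|(\bI-\bP_1)\mathbf z_n\|_\Bes\le\|\bP_1\mathbf z_n\|_\Bes$, then Lemma \ref{local} gives
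\[
\|\bP_1\mathbf z_{n+1}\|_\Bes\ge(e^{\tau_0}-C\delta_1)\|\bP_1\mathbf z_n\|_\Bes,\qquad
\|(\bI-\bP_1)\mathbf z_{n+1}\|_\Bes\le(\tfrac14e^{\tau_0}+C\delta_1)\|\bP_1\mathbf z_n\|_\Bes .
\]
For small $\delta_1$, induction shows that $\|\bP_1\mathbf z_n\|_\Bes\ge2^n\|\mathbf z_0\|_\Bes$. Hence $\mathbf z_0=0$.
\end{proof}

\subsection{Proof of the stability result}

\begin{proof}[Proof of Theorem \ref{main}]
Take $g_0=\id$. For small $y=(T-1,X)$, let $\f_y$ represent the data $(F_1,TF_2)(X+T\cdot)$ in the chart at $\id$. The map $y\mapsto\f_y\in\Bes$ is continuous. For $\mathbf F=U_*[0]$ these are the data of $U_\id(\cdot+y/T)$ at $t=-1$. Hence
\[
\f_y=\mathbf Jy+O(\eps+|y|^2)\quad\text{in }\Bes,
\]
where $\mathbf J:\R^{1+d}\to\rg\bP_1$ is an isomorphism. Proposition \ref{manifold}(iii) gives $\p(\f_y)=-\mathbf Jy+O(\eps+|y|^2)$. So $y\mapsto y+\mathbf J^{-1}\p(\f_y)$ maps a closed ball of radius $C\eps$ continuously into itself. At a fixed point, $\p(\f_y)=0$.

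Put $U(t,x)=U_{\f_y}(\frac{t-T}T,\frac{x-X}T)$ and $g=g(\Theta_\infty(\f_y))$. Then $U$ has data $\mathbf F$. We have $\|\f_y\|_\Bes\lesssim\eps$ and $\|\f_y\|_{\Hil^s}\lesssim\|\mathbf F-U_*[0]\|_{\Hil^s(\B_2)}$, see Appendix \ref{app}. Propositions \ref{manifold} and \ref{higher} now give all assertions.
\end{proof}

\section{Instability in the critical Sobolev space}

\subsection{The effect of a pulse}
Let $\nu=\frac{d-1}2$, and let $\chi_+^a$ be the distribution $y_+^a/\Gamma(a+1)$, continued analytically in $a$. Since $\chi_+^{-\nu}$ is not constant, we can fix a real $h\in C_c^\infty(\R)$ with $c_h:=\langle\chi_+^{-\nu}(-y),h'(y)\rangle\ne0$. For a smooth function $B$ on $\Sp^{d-1}$ and large $\lambda$, define
\[
\mathbf k_\lambda[B](\xi)=\lambda^{-\nu}B\big(\tfrac\xi{|\xi|}\big)\big(h(\lambda(|\xi|-1)),\,\lambda h'(\lambda(|\xi|-1))\big).
\]
For integers $k\ge1$ we have $\|\mathbf k_\lambda[B]\|_{\Hil^k}\le(C_k\|B\|_{L^2}+O(\lambda^{-1}))\lambda^{k-d/2}$, since a derivative that falls on $B$ produces no factor $\lambda$. Interpolating between $k=1$ and $k=d$, we get
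\begin{equation}\label{pulsenorm}
\|\mathbf k_\lambda[B]\|_\Bes\le C\|B\|_{L^2(\Sp^{d-1})}+O(\lambda^{-1}),\qquad C=C(d,h).
\end{equation}
We abbreviate $\mathbf k_\lambda(\theta)=\mathbf k_\lambda[\theta\cdot\psi|_{\Sp^{d-1}}]$ for $\theta\in\R^{d_*}$.

\begin{lem}\label{kick}
The linear maps $M_\lambda\theta:=\Theta_{\rm lin}(\mathbf k_\lambda(\theta))$ converge to an invertible map as $\lambda\to\infty$.
\end{lem}

\begin{proof}
On $t<0$, the distribution $\Phi=\chi_+^{-\nu}(t^2-|x|^2)$ is supported in the cone, is homogeneous of degree $1-d$, and solves $\Box\Phi=0$. Its gradient is parallel to $x_\mu$, and $x^\mu D_\mu\psi_a=0$ by \eqref{boost}. Hence $\Phi\psi_a$ solves Eq.~\eqref{jacobi}. That equation is formally self-adjoint, so for smooth solutions $w$ on $K$ the pairing
\[
\Omega_a=\int\big(D_0w\cdot\Phi\psi_a-w\cdot D_0(\Phi\psi_a)\big)\,dx
\]
is independent of $t$. By homogeneity, $\Omega_a$ is a fixed functional of $\w(\tau)$, of order at most $d$. It therefore vanishes on $\mathcal J_1$ and, by \eqref{pointwise}, on the remainders $r$. Thus $\Omega_a(\f)=\Omega_a(\bP_0\f)$ for smooth $\f$, and
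\[
\Omega_a(\mathbf k_\lambda(\theta))=\Omega_a(\boldsymbol\psi_b)(M_\lambda\theta)^b .
\]
On the other hand, in the variable $y=\lambda(t+|x|)$ we have $\Phi=(|t|+|x|)^{-\nu}\lambda^\nu\chi_+^{-\nu}(-y)$. The two terms in $\Omega_a$ contribute equally in the limit, and
\[
\lim_{\lambda\to\infty}\Omega_a(\mathbf k_\lambda(\theta))=2^{1-\nu}c_h\,\theta^b\int_{\Sp^{d-1}}\psi_a\cdot\psi_b .
\]
This Gram matrix is invertible by \eqref{trace}. Hence the square matrix $(\Omega_a(\boldsymbol\psi_b))$ is invertible too, and the claim follows.
\end{proof}

\subsection{Backward propagation of a pulse}
The next lemma is an instance of geometric optics for short pulses, cf.~\cite{AR}. Its point is that $C$ depends neither on the background nor on the length of the time interval.

\begin{lem}\label{back}
Let $U$ be a smooth wave map on $K\cap\{\tau\le\tau_1\}$ whose data at $\tau_1$ are $\bar\f$ in the chart at $g_0$. Let $\p_\lambda\to0$ in $\rg\bP_1$, and let $B_\lambda$ be bounded in $C^\infty(\Sp^{d-1})$. For large $\lambda$ there is a smooth wave map $U^\lambda$ on $K\cap\{\tau\le\tau_1\}$ with data $\bar\f+\p_\lambda+\mathbf k_\lambda[B_\lambda]$ at $\tau_1$, such that
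\[
\sup_{\tau\le\tau_1}\|\bU^\lambda(\tau)-\bU(\tau)\|_\Bes\le C\|B_\lambda\|_{L^2}+o(1),\qquad C=C(d,h).
\]
Moreover, $U^\lambda\to U$ uniformly, and $\bU^\lambda\to\bU$ in $C([0,\tau_1],\Hil^1)$.
\end{lem}

\begin{proof}
Rescale the time interval to $[-e^{\tau_1},-1]$. In this proof, implicit constants may depend on $U$ and $\tau_1$. By extending the initial data and using Cauchy stability, we extend $U$ to a smooth wave map on $|x|\le|t|+2r$ for some $r>0$. Cut $\p_\lambda$ off outside $\overline\B$ so that it is supported in $\B_{1+r}$, add it to the data at $t=-1$, and solve backwards. This gives wave maps $\bar U^\lambda\to U$ in $C^\infty$. Choose frames $\bar R^\lambda$ for them that converge in $C^\infty$.

We look for $U^\lambda=\bar R^\lambda\Psi^{-1}(w)$ with $w$ supported in $|x|\le|t|+r$. By Eq.~\eqref{frame}, we must solve $D^\mu D_\mu w+Qw=\mathcal E(w)$. Each term of $\mathcal E$ is one of $w$, $\pd w$, $\pd w\,\pd w$, multiplied by a smooth function of $(t,x)$ and by an analytic function of $w$ that vanishes at $0$.

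We use the norm \eqref{semi}. Since $\nu\ge1$, Taylor expansion of the change of chart shows that the required data are $\mathbf k_\lambda[\tilde B_\lambda]$, up to an error $\mathbf e$ with $|\nabla\mathbf e|_\lambda\lesssim\lambda^{-1}$. Here $|\tilde B_\lambda|\le|B_\lambda|$, because $|D\Psi^{-1}|$ is maximal at $0$. Let $\beta(t,\cdot)$ be the $D$-parallel transport of $\tilde B_\lambda$ along the generators of the lightcone. Then $|\beta(t,\cdot)|=|\tilde B_\lambda|$, as $A_\mu$ is antisymmetric. Put
\[
w^0=(\lambda|t|)^{-\nu}\beta\big(t,\tfrac x{|x|}\big)h(\lambda(t+|x|)).
\]
In $D^\mu D_\mu w^0$ the terms with $h''$ cancel, and the coefficient of $h'$ vanishes on the lightcone. Therefore
\[
|D^\mu D_\mu w^0+Qw^0|_\lambda\lesssim\lambda^{-1},\qquad|w^0|_\lambda+|\pd w^0|_\lambda\lesssim1 .
\]

Let $z=w-w^0$ and $E(t)=\lambda|\pd_{t,x}z(t)|_\lambda$, so that $E(-1)\lesssim1$. Denote by $\|\cdot\|_M$ the multiplier norm associated with $|\cdot|_\lambda$. Rescaling $x$ by $\lambda$ and using the Sobolev inequalities in dimension $d\ge3$, we find
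\[
\|z\|_M\lesssim\lambda^{-1}E,\qquad\|\pd z\|_M\lesssim E,\qquad\|w^0\|_M\lesssim\lambda^{-1},\qquad\|\pd w^0\|_M\lesssim1 .
\]
Poincar\'e's inequality gives $|z|_\lambda\lesssim\lambda^{-1}E$. As long as $E\le\lambda^{1/2}$, it follows that $|w|_\lambda+|\pd w|_\lambda+|\pd w\,\pd w|_\lambda\lesssim1$, and so $\lambda|\mathcal E(w)|_\lambda\lesssim\lambda\|w\|_M\lesssim1+E$. The energy inequality and Gronwall's lemma give $E\lesssim1$. For large $\lambda$ this closes the bootstrap. Since $\pd w$ stays bounded, the solution is smooth on the whole interval.

At time $t$, the rescaled data of $U^\lambda-\bar U^\lambda$ are thus $\mathbf k_{\lambda|t|}[\hat B]$ with $|\hat B|=2|\tilde B_\lambda|$, up to an error $O(\lambda^{k-d/2-1})$ in $\Hil^k$ for $1\le k\le d$. Interpolation and \eqref{pulsenorm} give the bound in $\Bes$. The convergence statements follow from $\|w\|_{L^\infty}\lesssim\lambda^{-1}$ and $\|\pd w\|_{L^2}\lesssim\lambda^{1-d/2}$.
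\end{proof}

\subsection{Moving the blowup profile}

\begin{prop}\label{step}
For every $g_0\in G$ there are $\delta_2,C>0$ with the following property. Let $|\Theta^0|,|\Theta^1|<\delta_2$, and let $U$ be a smooth wave map on $K$ with $\bU(\tau)\to\bU_{g(\Theta^0)}$ in $\Bes$. For large $\lambda$ there are smooth wave maps $U^\lambda$ on $K$ such that
\begin{enumerate}[(i)]
\item $\bU^\lambda(\tau)\to\bU_{g(\Theta^1)}$ in every $\Hil^s$ as $\tau\to\infty$;
\item $\limsup_{\lambda\to\infty}\sup_\tau\|\bU^\lambda(\tau)-\bU(\tau)\|_\Bes\le C|\Theta^1-\Theta^0|$;
\item as $\lambda\to\infty$, $\bU^\lambda(\tau)\to\bU(\tau)$ in $\Hil^1$ locally uniformly in $\tau$, and $U^\lambda\to U$ uniformly at $\tau=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\delta_2\ll\delta\ll\min\{\delta_0,\delta_1\}$, depending only on $g_0$. Take $\tau_1$ such that $U$ has $\Bes$-norm at most $\delta/2$ in the chart at $g_0$ for $\tau\ge\tau_1$, and let $\bar\f$ be its data at $\tau_1$. We apply Propositions \ref{manifold} and \ref{higher} with initial time $\tau_1$. Lemma \ref{unique} gives $\p(\bar\f)=0$ and $U_{\bar\f}=U$. Hence $\Theta_\infty(\bar\f)=\Theta^0$.

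The map $\theta\mapsto\Theta_\infty(\bar\f+\mathbf k_\lambda(\theta))-\Theta^0-M_\lambda\theta$ vanishes at $0$ and has Lipschitz constant $O(\delta)$. By Lemma \ref{kick} and the contraction principle, there is $\theta_\lambda$ with $|\theta_\lambda|\lesssim|\Theta^1-\Theta^0|$ such that $\f_\lambda=\bar\f+\mathbf k_\lambda(\theta_\lambda)$ satisfies $\Theta_\infty(\f_\lambda)=\Theta^1$. For $\tau\ge\tau_1$ put $U^\lambda=U_{\f_\lambda}$. This gives (i), and it gives (ii) for $\tau\ge\tau_1$.

We claim that $\p_\lambda:=\p(\f_\lambda)\to0$. Let $\p$ be a subsequential limit, and let $\hat U$ be the maximal smooth solution with data $\bar\f+\p$ at $\tau_1$. We use the weak--strong energy argument of \cite{Stru}. The difference $z=U^\lambda-\hat U$ satisfies $|z|\le2$ and $U^\lambda\cdot\pd_tz=-z\cdot\pd_t\hat U$. Eq.~\eqref{wm} therefore gives
\[
|\Box z\cdot\pd_tz|\le C_{\hat U}(|z|^2+|\pd z|^2)
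\]
on compact time intervals. Since $\mathbf k_\lambda(\theta_\lambda)\to0$ in $\Hil^1$, we get $\bU^\lambda(\tau)\to\hat\bU(\tau)$ in $\Hil^1$ along the subsequence, locally uniformly in $\tau$. The Fatou property of $\Bes$ gives $\|\hat\bU(\tau)-\bU_{g_0}\|_\Bes\lesssim\delta$. So $\hat U$ is global by Lemma \ref{local}, and $\p=0$ by Lemma \ref{unique}. This proves the claim, as well as (iii) for $\tau\ge\tau_1$.

Finally, Lemma \ref{back} continues $U^\lambda$ to $0\le\tau\le\tau_1$ and gives (ii) and (iii) there.
\end{proof}

\subsection{Proof of the instability results}

\begin{proof}[Proof of Theorem \ref{drift}]
We norm $\Bes_q$ by the $\ell^q$-sum of the $\Hil^{d/2}(\R^d)$-norms of the inhomogeneous dyadic blocks of $\mathsf E\f$. If $\mathbf h_\lambda$ is bounded in $\Bes_q$ and tends to $0$ in $\Hil^1$, then each of its blocks tends to $0$. Hence
\begin{equation}\label{orth}
\|\f+\mathbf h_\lambda\|_{\Bes_q}^q\le\|\f\|_{\Bes_q}^q+\|\mathbf h_\lambda\|_{\Bes_q}^q+o(1),
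\end{equation}
uniformly for $\f$ in compact sets.

Consider a finite or infinite chain $g^0=\id,g^1,g^2,\dots$ such that Proposition \ref{step} applies to each pair $U_{g^i},U_{g^{i+1}}$, with a bound in (ii) that is smaller than some $\eps_i$. We construct smooth wave maps $U^{(i)}$ converging to $U_{g^i}$, starting from $U^{(0)}=U_\id$ and $\tau_0=0$. Given $U^{(i)}$ with $i\ge1$, choose $\tau_i\ge\tau_{i-1}+1$ such that $\|\bU^{(i)}(\tau)-\bU_{g^i}\|_\Bes\le\eps_{i-1}$ for $\tau\ge\tau_i$. Let $U^{(i+1)}$ be given by Proposition \ref{step}. By \eqref{orth} and induction, we can take $\lambda$ so large that
\begin{equation}\label{chain}
\sup_\tau\|\bU^{(i+1)}-\bU^{(i)}\|_\Bes\le\eps_i,\qquad
\sup_{\tau\le\tau_j}\|\bU^{(i+1)}-\bU^{(j)}\|_{\Bes_q}^q\le C\sum_{l=j}^i\eps_l^q\quad(0\le j\le i),
\end{equation}
with $C=C(d,q)$. We also require $|U^{(i+1)}-U^{(i)}|\le2^{-i}\eps_0$ at $\tau=0$.

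For (i), let $G_0$ be a smooth path from $\id$ to $g$, and divide it into $N$ equal parts. By compactness, for large $N$ this gives a chain with $\eps_i=C_g/N$. Put $U=U^{(N)}$. It converges to $U_g$ in every $\Hil^s$. By \eqref{chain}, $\|\bU(0)-\bU_\id\|_{\Bes_q}\lesssim N^{1/q-1}$. For $\tau_{j-1}\le\tau\le\tau_j$, we compare $U$ successively with $U^{(j)}$, $U^{(j-1)}$ and $U_{g^{j-1}}$, and obtain $\|\bU(\tau)-\bU_{g^{j-1}}\|_{\Bes_q}\lesssim N^{1/q-1}$. For $\tau\ge\tau_N$ the same holds with $U_g$. These bounds tend to $0$ as $N\to\infty$, because $q>1$.

For (ii), take a path that visits each point of a countable dense subset of $G$ infinitely often. Subdivide its legs so finely that $\sum_i\eps_i^q$ is as small as we wish. By \eqref{chain}, $\bU^{(i)}$ converges in $\Bes_q$, locally uniformly in $\tau$. The limit $U$ solves Eq.~\eqref{wm}, since the maps are bounded and converge in $H^1_{\rm loc}$. Moreover, $\|\bU(\tau_j)-\bU_{g^j}\|_{\Bes_q}\to0$, and every $g\in G$ is a limit point of $(g^j)$.

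In both cases the initial perturbation is small in $\Bes_q(\B)$, and its first component is small in $L^\infty$. We extend it by $\mathsf E$, add $U_*[0]$, and project onto the tangent bundle of $\Sp^d$. By Appendix \ref{app}, this gives the required data on $\B_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{false}]
Fix $g$ with $U_g\ne U_\id$, and take the solutions of Theorem \ref{drift}(i) with $\eps=\frac1n$. (For $q=\infty$, use those for $q=2$.) Suppose that there are $(T_n,X_n,g_n)\to(1,0,\id)$ with $\sup_t\|\mathbf D_{g_n}^{T_n,X_n}(t)\|_{\Bes_q}\to0$. The limiting profile at $(1,0)$ is $U_g$, so $\rho_n:=|T_n-1|+|X_n|>0$ for large $n$.

Rescale by $\rho_n$ about $(1,0)$, look at the time $1-10\rho_n$, and pass to a subsequence. We obtain $g'\in G_0$ and $y\ne0$ such that $U_{g'}$ and $U_\id(\cdot-y)$ have the same data on $\{-10\}\times\B_8$. Then they agree on an open set and, being rational, everywhere. This is impossible, since they are singular at different points.
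\end{proof}

\appendix
\section{Some results on Besov spaces}\label{app}

We refer to \cite{BCD} for paraproducts and composition estimates. The space $\A$ is a Banach algebra, and $B^{d/2}_{2,1}\subseteq\A\subseteq C(\overline\B)$.

\begin{lem}
On a ball we have, for $0\le\alpha<\frac1{d+1}$, $s\ge\frac d2$ and $1\le q\le\infty$,
\begin{align}
\|fh\|_{B^{d/2-1+\alpha}_{2,1}}&\lesssim\|f\|_\A\|h\|_{B^{d/2-1+\alpha}_{2,1}},\label{prod1}\\
\|fh\|_{B^{s-1}_{2,q}}&\lesssim\|f\|_{L^\infty}\|h\|_{B^{s-1}_{2,q}}+\|f\|_{B^s_{2,q}}\|h\|_{B^{d/2-1}_{2,\infty}} .\label{prod2}
\end{align}
\end{lem}

\begin{proof}
Extend to $\R^d$ and use Bony's decomposition. The regularity index is positive, so the terms in which the frequency of $f$ is at most comparable to that of $h$ only require $f\in L^\infty$. It remains to bound $f_\lambda h_{\ll\lambda}$.

For \eqref{prod1}, note that $r:=\frac d2-1+\alpha<\frac dp$. With $\frac1{\tilde p}=\frac12-\frac1p$, Bernstein's inequality gives $\|h_{\ll\lambda}\|_{L^{\tilde p}}\lesssim\lambda^{d/p-r}\|h\|_{B^r_{2,1}}$, and we put $f_\lambda$ in $L^p$. For \eqref{prod2}, use $\|h_{\ll\lambda}\|_{L^\infty}\lesssim\lambda\|h\|_{B^{d/2-1}_{2,\infty}}$.
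\end{proof}

Changes of chart, and the projection onto the tangent bundle of $\Sp^d$, act on perturbations of smooth data by maps of the form
\[
\f\mapsto\big(H_1(\xi,f_1),\,H_2(\xi,f_1)+H_3(\xi,f_1)f_2\big),\qquad H_1(\xi,0)=H_2(\xi,0)=0,
\]
with smooth $H_i$. By \eqref{prod2} and Moser's estimate, such a map is Lipschitz near $0$ in $\Bes$. It also increases the norms of $\Hil^s$, $s>\frac d2$, and of $\Bes_q$ by at most a constant factor, as long as $\|f_1\|_{L^\infty}+\|f_2\|_{B^{d/2-1}_{2,\infty}}$ is small.

\end{document}
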